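\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\newcommand{\Om}{\Omega}

\begin{document}

\title{Rigidity for critical sets of the Riesz functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Alexandrov theorem for the Riesz rearrangement inequality, with all three sets unknown. Take three measurable sets of finite measure in $\R^d$, $d\ge2$, one of them of finite perimeter, which solve the Euler--Lagrange equations with positive multipliers. If their supports are connected, they are homothetic ellipsoids; in general, they contain three such ellipsoids as isolated components. The proof rests on a Heintze--Karcher inequality for multilinear functionals. The same method gives the cases of equality in the Brascamp--Lieb--Luttinger inequality in every dimension, and shows that the nonnegative critical points of Young's inequality are Gaussians.
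\end{abstract}

\maketitle

\section{Introduction}

Let $\Om_1,\Om_2,\Om_3$ be measurable subsets of $\R^d$ of finite positive measure. We want to determine when there are three positive constants $c_i$ such that
\begin{equation}\label{f:crit}
u_i(x):=|\Om_j\cap(-x-\Om_k)|=c_i\qquad\forall x\in\partial^*\Om_i .
\end{equation}
Here $\{i,j,k\}=\{1,2,3\}$, and $\partial^*$ is the essential boundary. These are the Euler--Lagrange equations, at fixed volumes, of the {\it Riesz functional}
$$J(\Om_1,\Om_2,\Om_3)=\iint\chi_{\Om_1}(x)\chi_{\Om_2}(y)\chi_{\Om_3}(-x-y)\,dx\,dy .$$
No metric enters the problem: it is unchanged if the three sets are transformed by the same invertible linear map, or translated by vectors with zero sum. We first place it among the known rigidity results, and then give the answer.

\bigskip
{\bf Historical background.} Balls are not only the minimizers in the isoperimetric problem. By Alexandrov's theorem \cite{Al} they are its only bounded, smooth, connected critical points, and Delgadino and Maggi \cite{DM} showed that critical sets of finite perimeter and finite volume are unions of equal balls. For smooth critical sets of the fractional perimeter see \cite{CFSW,CFMN}.

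Conditions on volumes of intersections have a parallel history. Magnanini, Prajapat and Sakaguchi \cite{MPS} studied domains for which $|\Om\cap B_r(x)|$ is constant on $\partial\Om$ for all small $r$. Magnanini and Marini \cite{MM} replaced the ball by a convex body $K$: if $\Om$ has finite measure and $|\Om\cap(x+rK)|$ is constant on $\partial\Om$ for {\it every} $r>0$, then $\Om$ and $K$ are homothetic ellipsoids. Meyer, Reisner and Schmuckenschl\"ager \cite{MRS} proved that a symmetric convex body $K$ is an ellipsoid if, for some $r>0$, the function $|K\cap(x+rK)|$ is constant on {\it every} dilate of $\partial K$.

Bucur and Fragal\`a \cite{BF} obtained rigidity from a single radius. They proved that a nondegenerate measurable set of finite measure, with $|\Om\cap B_r(x)|$ constant on $\partial^*\Om$, is a union of equal balls, and they read this as an Alexandrov theorem for a simplified Riesz inequality. In our notation they consider the triple $(\Om,-\Om,B_r)$, whose third set is frozen. Their proof, extended to other radial kernels in \cite{BF2}, uses moving planes, and thus depends on the symmetry of the frozen set.

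For the full inequality of Riesz \cite{Ri}, only the maximizers have been classified, as far as we know. This is Burchard's theorem \cite{Bu}: they are homothetic ellipsoids, provided the numbers $|\Om_i|^{1/d}$ satisfy the strict triangle inequalities. A stable version is due to Christ \cite{Ch1}. For the multilinear extension by Rogers \cite{Ro} and Brascamp, Lieb and Luttinger \cite{BLL}, even the maximizers appear to be known only in special cases. These include multiple convolutions \cite{Bu}, Gowers norms \cite{Ch3}, and dimension one under a genericity assumption \cite{Ch2}.

\bigskip
{\bf The results.} Sets are identified up to null sets. The {\it interior} of a measurable set $\Om$ is the largest open set contained in $\Om$ up to a null set, and the {\it components} of $\Om$ are the connected components of its interior. The {\it support} of $\Om$ is that of the measure $\chi_\Om\,dx$. A triple is {\it standard} if it has the form
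$$E_i=z_i+R_iE,\qquad z_1+z_2+z_3=0,\qquad R_i<R_j+R_k,$$
where $E$ is an open ellipsoid centred at the origin. Standard triples satisfy \eqref{f:crit}.

Since $J$ is homogeneous, the functional $J-\sum c_i|\Om_i|$ is stationary under a simultaneous dilation of the three sets if and only if
\begin{equation}\label{f:poho}
2J(\Om_1,\Om_2,\Om_3)=c_1|\Om_1|+c_2|\Om_2|+c_3|\Om_3| .
\end{equation}
This follows from \eqref{f:crit} as soon as one of the sets has finite perimeter (Proposition \ref{p:poho}).

\begin{theorem}\label{t:main}
Let $d\ge2$, and let $\Om_1,\Om_2,\Om_3\subset\R^d$ be measurable sets of finite positive measure which satisfy \eqref{f:crit} with positive constants. Assume that one of them has finite perimeter or, more generally, that \eqref{f:poho} holds.
\begin{itemize}
\item[(i)] There is a standard triple $(E_1,E_2,E_3)$ such that $E_i\subset\Om_i$ and $\Om_i\setminus E_i$ lies at positive distance from $E_i$. In particular, if the support of $\Om_i$ is connected, then $\Om_i=E_i$.
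\item[(ii)] Every triple $(U_1,U_2,U_3)$ of components of $\Om_1,\Om_2,\Om_3$ is either standard, or {\em separated} (that is, $0\notin U_1+U_2+U_3$), or {\em nested} (that is, $U_j+U_k\subset-U_i$ for some $i$).
\end{itemize}
\end{theorem}

\begin{remark}
No convexity, symmetry or nondegeneracy is assumed, but without connectedness an arbitrary remainder may occur. Let $c$ be the constant of a triple of unit balls. Take $M^2$ translates of this triple, whose third members are centred at points $-a_\alpha-b_\beta$, $1\le\alpha,\beta\le M$, with the available parameters generic and far apart. Add the sets $a_\alpha+N$ to $\Om_1$ and the sets $b_\beta+N$ to $\Om_2$, where $N$ is any subset of $B_{1/2}$ of measure $c/M$. Then \eqref{f:crit} still holds.
\end{remark}

\begin{remark}\label{r:ball}
If $\Om_3$ is a ball, as in \cite{BF}, Theorem \ref{t:main} remains true without the equation on $\partial\Om_3$. One takes as $c_3$ the mean of $u_3$ over this sphere, and assumes it to be positive.
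\end{remark}

Applying Theorem \ref{t:main} to $(\Om,-\Om,K)$ gives a counterpart of \cite{MM} with only one radius.

\begin{corollary}\label{c:K}
Let $d\geq 2$, let $K=-K$ be a convex body, and let $\Om$ have finite positive measure and connected support. If $|\Om\cap(x+K)|$ is a positive constant on $\partial^*\Om$, and $|\Om\cap(x+\Om)|$ is a positive constant on $\partial K$, then $\Om$ and $K$ are homothetic ellipsoids.
\end{corollary}

In particular, a symmetric convex body $K$ is an ellipsoid as soon as $|K\cap(x+K)|$ is constant on $\partial K$. Thus, for $r=1$, a single level is enough in \cite{MRS}.

The next consequence of the method concerns Young's convolution inequality, whose maximizers are well known to be Gaussians (see \cite{Li}).

\begin{corollary}\label{c:young}
Let $d\ge1$ and $p_i\in(1,\infty)$, with $\sum1/p_i=2$. Let $f_i\in L^{p_i}(\R^d)$ be nonnegative and nonzero, and assume that, for some $\lambda_i>0$,
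$$(f_j*f_k)(-x)=\lambda_if_i(x)^{p_i-1}\quad\text{a.e.},\qquad i=1,2,3 .$$
Then each $\log f_i$ is a strictly concave quadratic polynomial.
\end{corollary}

We finally turn to more than three sets. Let $n\ge2$, and let $L_1,\dots,L_m$ be pairwise non-proportional linear forms on $\R^n$ which span the dual space. They also act as maps $(\R^d)^n\to\R^d$, and we put
\begin{equation}\label{f:J}
J(\Om_1,\dots,\Om_m)=\int_{(\R^d)^n}\prod_{j=1}^m\chi_{\Om_j}(L_jX)\,dX .
\end{equation}
The Brascamp--Lieb--Luttinger inequality states that $J(\Om_1,\dots,\Om_m)\le J(\Om_1^*,\dots,\Om_m^*)$, where $\Om_j^*$ is the centred open ball with the same measure as $\Om_j$. We call the forms {\it irreducible} if they cannot be split into two nonempty families whose spans meet only at $0$. We call the measures $|\Om_j|$ {\it admissible} if $J(\Om_1^*,\dots,\Om_m^*)$ increases strictly when any one of the balls is enlarged.

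\begin{theorem}\label{t:bll}
Let $d\ge1$. Assume that the forms are irreducible and the measures admissible. Then $J(\Om_1,\dots,\Om_m)=J(\Om_1^*,\dots,\Om_m^*)$ if and only if there are $A\in SL(d)$ and $Z\in(\R^d)^n$ such that $\Om_j=L_jZ+A\Om_j^*$ for every $j$.
\end{theorem}

Both assumptions are normalizations. A reducible functional is a product of smaller ones. If admissibility fails at the index $j$, then deleting the $j$-th set changes neither side of the equality. For $m=3$, $n=2$ one recovers Burchard's theorem.

\bigskip
{\bf About the proofs.} There are no reflections to start from, so we follow the scheme used for constant mean curvature in \cite{Ros,DM}: an integral identity forces equality in an inequality of Heintze--Karcher type. Our inequality is Proposition \ref{p:HK}. It is obtained by cutting the sets into parallel chords, and its equality case says that the midpoints of interacting chords satisfy a linear relation. The main work is to recover ellipsoids from this relation, for sets which need not be convex and whose boundary may have positive measure.

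The deficit in our inequality is the derivative of $J$ under the sliding of intervals used in \cite{Ro,BLL,Br}. Such sliding has been applied to critical points in \cite{CHVY,GPSY} and, for an affine invariant problem, in \cite{MSY}. That coplanar midpoints characterize ellipsoids among convex bodies is the Bertrand--Brunn theorem; a local version of it is also at the heart of \cite{Bu}. In Theorem \ref{t:bll} we pass from a local to a global statement along a symmetrization flow, an idea taken from \cite{Ch1,Ch2}. The product trick in Corollary \ref{c:young} is inspired by \cite{Li}.

\section{Preliminaries}

This section contains two lemmas on chords, the Heintze--Karcher inequality, and a local criterion for a boundary to be a quadric. Unless otherwise stated, $d\ge2$.

\subsection{About chords}
For a measurable set $\Om$, we write $\partial\Om$ for the set of points $x$ such that $0<|\Om\cap B_\rho(x)|<|B_\rho|$ for all $\rho>0$. It is the closure of $\partial^*\Om$ (see \cite[Section 2.2]{BF}). Up to a null set, $\Om$ is the disjoint union of its components and of its {\it residual part} $F=\Om\cap\partial\Om$. The components and $F$ are called the {\it pieces} of $\Om$.

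We say that an open set $U$ is {\it regular} if every ball centred in $U^c$ meets $U^c$ in positive measure. Each component $U$ of $\Om$ is regular, and $\partial U\subset\partial\Om$. A {\it chord} of $U$ is a connected component of the intersection of $U$ with a line. Every compact subsegment of a chord remains in $U$ when slightly moved, so chords depend lower semicontinuously on the line.

We shall use the following construction. Let $W$ be an open set of finite measure, $B=B_\rho(z)\subset W$ and $a\in\partial B$. Translate $B$ in the direction $z-a$ for as long as it stays in $W$. The region swept is an open convex set $C\subset W$, and the closed front hemisphere of the last ball contains a point $c\in\partial W$. A point $a'\in\partial B$ with $|a'-a|<\rho$ lies on the open rear hemisphere of $B$, where $\partial C$ contains no segment. Hence
\begin{equation}\label{f:push}
(a',c)\subset C\quad\text{and}\quad|a'-c|\ge\rho/2\qquad\text{if } a'\in\partial B,\ |a'-a|<\rho .
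\end{equation}

\begin{lemma}\label{l:const}
Let $U$ be a connected regular open set of finite measure, and let $w$ be continuous on $\R^d$. If, on almost every line, $w$ has equal values at the two ends of each chord of $U$, then $w$ is constant on $\partial U$.
\end{lemma}

\begin{proof}
Let $(a,b)$ be any bounded chord. By regularity, the lines which meet $U^c$ both near $a$ and near $b$ form a set of positive measure, and they carry chords close to $(a,b)$. Thus $w(a)=w(b)$.

Two points of $\partial U$ nearest to $z\in U$ are the ends of a chord, so $w$ has the same value $\bar w(z)$ at all of them. Let $z_h\to z$, with nearest points $a_h\to a$, and take $C$ and $c$ as above, with $B$ the largest ball in $U$ centred at $z$. Fix $x\in(a,c)\cap B$, and choose $x_h\in(a_h,c)$ with $x_h\to x$. For large $h$, the segment $(a_h,x_h]$ lies in the largest ball centred at $z_h$, and $[x_h,c)\subset C$. So $(a_h,c)$ is a chord, and $w(a_h)=w(c)=w(a)$. Hence $\bar w$ is locally constant, and so constant. Nearest points are dense in $\partial U$.
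\end{proof}

Two sets {\it cross} if they intersect and neither contains the other.

\begin{lemma}\label{l:cross}
Let $P,Q$ be connected open sets of finite measure which cross. There is $\rho>0$ such that, for every small $h\in\R^d$, one can find an open convex set $C\subset(P+h)\cap Q$ and points $a\in\partial(P+h)$, $b\in\partial Q$ with $(a,b)\subset C$ and $|a-b|\ge\rho$.
\end{lemma}

\begin{proof}
Let $W$ be a connected component of $P\cap Q$. Since $P$ and $Q$ are connected, $\partial W$ meets both $P$ and $Q$. Hence ${\rm dist}(\cdot,\partial P)-{\rm dist}(\cdot,\partial Q)$ takes both signs along some compact path in $W$. This remains true with $P+h$ in place of $P$. We thus find a ball $B\subset(P+h)\cap Q$, with radius bounded below independently of $h$, which touches $\partial(P+h)$ at a point $a_0$ and $\partial Q$ at a point $b_0$. If $|a_0-b_0|$ is at least the radius, take $C=B$. Otherwise apply \eqref{f:push} to both points. The point $c$ lies on $\partial(P+h)$ or on $\partial Q$, and we take $(c,b_0)$ or $(a_0,c)$ accordingly.
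\end{proof}

\subsection{About a Heintze--Karcher inequality}
Let $J$ be as in \eqref{f:J}, with $d\ge1$. Define $u_j$ by requiring that $J$ becomes $\int_Eu_j$ when $\Om_j$ is replaced by any set $E$. Thus $u_j(x)$ is the integral of $\prod_{i\ne j}\chi_{\Om_i}(L_iX)$ over $\{L_jX=x\}$, suitably normalized. Each $L_i$, $i\ne j$, is nonzero on $\ker L_j$, and can be completed there to a basis by other forms of the family. Therefore, for sets with bounded measures,
\begin{equation}\label{f:cont}
\sup|u_j-\tilde u_j|\le C\sum_{i\ne j}|\Om_i\,\Delta\,\tilde\Om_i| .
\end{equation}
In particular $u_j$ is continuous, and \eqref{f:crit} extends to $\partial\Om_i$.

We begin with intervals. In the next lemma we allow $n=1$, and the nonzero spanning forms $L_j$ may be proportional. Let $I_j=(l_j,r_j)$ be bounded intervals such that the hyperplanes $\{L_j=l_j\}$, $\{L_j=r_j\}$ are all distinct. Set
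$$K=\{t\in\R^n: L_jt\in I_j\ \forall j\},\qquad\tau_j(s)=|L_j|^{-1}\mathcal H^{n-1}\big(\{L_jt=s,\ L_it\in I_i\ \forall i\ne j\}\big).$$
The index $j$ is {\it active} if $\tau_j(l_j)+\tau_j(r_j)>0$, that is, if it defines a facet of $K$.

\begin{lemma}\label{l:poly}
We have $\frac12\sum_j|I_j|\,(\tau_j(l_j)+\tau_j(r_j))\ge n|K|$. If equality holds and $K\neq\emptyset$, then $K$ has a centre of symmetry $c$, and $L_jc$ is the midpoint of $I_j$ for every active $j$.
\end{lemma}

\begin{proof}
Let $K\ne\emptyset$ and $K'=\frac12(K-K)$. The support function of $K'$ at $\pm L_j$ is at most $|I_j|/2$. So the left-hand side is at least $n$ times the mixed volume $V(K,\dots,K,K')$. By Minkowski's first inequality \cite[Theorem 7.2.1]{Sc}, $V(K,\dots,K,-K)\ge|K|$, with equality only if $K$ is centrally symmetric. This proves the inequality. In case of equality, we also have $L_j(K)=I_j$ for every active $j$.
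\end{proof}

Fix a direction $e$. If $x$ belongs to a component of $\Om_j$, let $x^\pm$ be the ends of the chord through $x$ parallel to $e$; they exist for a.e.\ $x$. If $x$ belongs to the residual part, let $x^\pm=x$. In both cases $x^\pm\in\partial\Om_j$. Given a tuple $P=(P_1,\dots,P_m)$ of pieces, with associated functions $u_j^P$, define
$$D_e(P)=\sum_j\int_{P_j}\frac{u_j^P(x^+)+u_j^P(x^-)}2\,dx-nJ(P).$$

\begin{proposition}\label{p:HK}
For arbitrary measurable sets of finite positive measure, $D_e(P)\ge0$ for all $e$ and $P$, and
\begin{equation}\label{f:HK}
nJ(\Om_1,\dots,\Om_m)+\sum_PD_e(P)\le\sum_j|\Om_j|\sup_{\partial\Om_j}u_j .
\end{equation}
\end{proposition}

\begin{proof}
By multilinearity, the left-hand side equals $\frac12\sum_j\int_{\Om_j}(u_j(x^+)+u_j(x^-))\,dx$, which gives \eqref{f:HK}. To see that $D_e(P)\geq0$, write $X=y+(t_1e,\dots,t_ne)$, with $y\in(e^\perp)^n$ and $t\in\R^n$. Then $L_jX$ runs along the line $L_jy+\R e$. If all the $P_j$ are components, $D_e(P)$ is the integral in $y$ of the sum, over all tuples of chords on these lines, of the deficit in Lemma \ref{l:poly}.

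In general, let $S$ be the set of residual indices. Each $j\in S$ contributes exactly $J(P)$ to the sum defining $D_e(P)$. The space $V=\bigcap_{j\in S}\ker L_j$ has dimension at least $n-\#S$. Slice $\R^n$ into translates of $V$, on which the factors with $j\in S$ are constant. On each translate apply Lemma \ref{l:poly} to the forms which do not vanish on $V$. Since no two forms are proportional on $\R^n$, the hyperplanes are distinct for almost every translate. It follows that the indices $j\notin S$ contribute at least $(\dim V)J(P)$.
\end{proof}

For the Riesz functional we need to spell out the case of equality. Parallel chords $I_1,I_2,I_3$ are {\it linked} if $0\in I_1+I_2+I_3$, {\it nested} if $I_j+I_k\subset-I_i$ for some $i$, and {\it centred} if their midpoints have zero sum. Denote components by $U_i$ and residual parts by $F_i$. Suppose that $D_e(P)=0$. Up to permuting the indices, the previous proof shows the following.
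\begin{itemize}
\item[(E0)] If $P=(U_1,U_2,U_3)$, then on almost every triple of lines in direction $e$ whose sum contains $0$, any linked chords are nested or centred. (An inactive index means that they are nested.)
\item[(E1)] If $P=(U_1,F_2,U_3)$, then for a.e.\ $x\in F_2$ and almost every line in direction $e$, no chord of $x+U_1$ crosses a chord of $-U_3$.
\item[(E2)] If $P=(U_1,F_2,F_3)$, then $u_1^P(x^\pm)=0$ for a.e.\ $x\in U_1$.
\item[(E3)] If $P=(F_1,F_2,F_3)$, then $J(P)=0$.
\end{itemize}

\begin{proposition}\label{p:poho}
Assume \eqref{f:crit} with positive constants. If one of the sets has finite perimeter, then \eqref{f:poho} holds.
\end{proposition}

\begin{proof}
Each $u_i$ vanishes at infinity, so $\partial\Om_i$ is bounded, and hence so is $\Om_i$. Let $\Om_3$ have finite perimeter. For $i=1,2$, the function $u_i$ is Lipschitz and equals $c_i$ on $\partial\Om_i$. Then $(u_i-c_i)\chi_{\Om_i\setminus\partial\Om_i}$ is Lipschitz, and $\nabla u_i=0$ a.e.\ on $\partial\Om_i$. This gives $\int_{\Om_i}{\rm div}\,((u_i-c_i)x)=0$. Adding these two identities and using Fubini's theorem, we obtain
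\begin{equation}\label{f:poho2}
d\,\big(2J-c_1|\Om_1|-c_2|\Om_2|\big)=-\sum_{i=1}^2\int_{\Om_i}x\cdot\nabla u_i=\int_{\partial^*\Om_3}u_3\,x\cdot\nu\,d\mathcal H^{d-1},
\end{equation}
where $\nu$ is the outer normal. The last integral equals $d\,c_3|\Om_3|$.
\end{proof}

\subsection{About chords with dependent midpoints}
Write points as $(x',t)\in\R^{d-1}\times\R$; here $B_N$ denotes a ball in $\R^{d-1}$. The {\it line} $(y,v)$ is $\{(y+tv,t):t\in\R\}$. If $(y,0)\in U_j$, the chord of $U_j$ through this point is given by $l_j(y,v)<t<r_j(y,v)$. The functions $r_j$ and $-l_j$ are lower semicontinuous. We set $m_j=(r_j+l_j)/2$.

\begin{proposition}\label{p:local}
Let $s\ge3$ and $\ell_1,\dots,\ell_s,\theta>0$. There are $N>0$ and $\e\in(0,\theta)$ with the following property. Let $U_1,\dots,U_s$ be regular open sets of finite measure such that:
\begin{itemize}
\item[(a)] $r_j>\ell_j-\e$ and $-l_j>\ell_j-\e$ on $B_N\times B_N$;
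\item[(b)] for every $v\in B_N$, the set $Y_j=\{y\in B_N:r_j(y,v)<\ell_j+\e\}$ satisfies $|B_N\setminus Y_j|\le\e$;
\item[(c)] for a.e.\ $v\in B_N$ and a.e.\ $y_1,\dots,y_s\in B_N$ with zero sum, if $\min(r_j,-l_j)(y_j,v)<\ell_j+\theta$ for all $j$, then $\sum_jm_j(y_j,v)=0$.
\end{itemize}
Then there are a vector $a$ and a quadratic form $Q$ such that, for $y$ near $0$,
\begin{equation}\label{f:model}
m_j(y,0)=a\cdot y+b_j,\qquad\tfrac14(r_j-l_j)^2(y,0)=\gamma_j+\beta_j\cdot y-Q(y),
\end{equation}
where $\sum b_j=0$, $\sum\beta_j=0$ and $|\sqrt{\gamma_j}-\ell_j|<\theta$.
\end{proposition}

\begin{proof}
We fix $N$ large, depending on $d$, $s$ and the $\ell_j$, and then take $\e$ small. The symbol $o(1)$ refers to $\e\to0$. A line is {\it short} for $U_j$ if $\min(r_j,-l_j)<\ell_j+\theta$ on it.

\smallskip
{\it (1) Midpoints are affine for almost every slope.} Fix $v$ for which (c) holds, and drop it from the notation. On $Y_j$ we have $m_j<\e$. By (b), every point of $B_{N/2}$ can be completed to a zero sum by points of the other $Y_i$, in a set of ways of positive measure. So (c) gives $|m_j|\le s\e$ a.e.\ on $Y_j\cap B_{N/2}$.

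Let $y,h\in B_{N/4}$, with $y,y+h\in Y_1$. For all $z\in B_1$ outside a set of measure $o(1)$, we have $z,z+h\in Y_2$, and $y+h+z$ can be completed to a zero sum by points of $Y_3,\dots,Y_s$, again in a set of ways of positive measure. Using (c) twice, almost surely
$$m_1(y+h)-m_1(y)=m_2(z+h)-m_2(z).$$
Any two choices of $y$ share a set of such $z$ of positive measure. Hence the left-hand side is a.e.\ equal to a bounded function $\varphi(h)$. Choosing $y$ with $y,\,y+h,\,y+h+h'\in Y_1$, we find $\varphi(h+h')=\varphi(h)+\varphi(h')$ for a.e.\ $h,h'\in B_{N/8}$. By mollification, $\varphi$ is linear on $B_{N/8}$. So $m_1$ is affine a.e.\ on $Y_1\cap B_{N/16}$, and the same holds for each $j$. By (c), these affine functions have the form
$$m_{j,v}(y)=a(v)\cdot y+b_j(v),\qquad\textstyle\sum_jb_j(v)=0 .$$
Using (c) once more, $m_j=m_{j,v}$ on almost every short line with $y\in B_{N/20}$. Moreover $m_{j,v}=o(1)$ on this ball, uniformly in $v$.

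\smallskip
{\it (2) Removing the exceptional lines.} Let $v\in B_N$ be arbitrary. Take slopes $v_h\to v$ as in (1), such that $m_{j,v_h}$ converges to an affine function $m'$. Suppose that $y\in B_{N/20}$ and $r_j(y,v)<\ell_j+\theta$. By regularity, the lines of slope $v_h$ which meet $U_j^c$ within distance $1/h$ of the upper end of this chord have positive measure. Among them we can choose non-exceptional lines $(y_h,v_h)\to(y,v)$. By lower semicontinuity, $r_j(y_h,v_h)\to r_j(y,v)$. The semicontinuity of $l_j$ then yields
$$l_j(y,v)\ge2m'(y)-r_j(y,v).$$
Symmetrically, the opposite inequality holds if $-l_j(y,v)<\ell_j+\theta$. If $\min(r_j,-l_j)<\ell_j+\theta/2$, either inequality implies the hypothesis of the other. Therefore
\begin{equation}\label{f:every}
m_j(y,v)=m'(y)\qquad\text{whenever } y\in B_{N/20},\ \min(r_j,-l_j)(y,v)<\ell_j+\theta/2 .
\end{equation}
By (b), this determines $m'$. So $v\mapsto m_{j,v}$ extends continuously to $B_N$, and \eqref{f:every} holds with $m'=m_{j,v}$ for every $v$.

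\smallskip
{\it (3) The ends are Lipschitz.} Drop the index $j$, and dilate so that $\ell=1$. Set $M=20d$; since $N$ is large, the previous conclusions hold for $|y|,|v|\le M$. By (a), (b) and \eqref{f:every}, $U$ contains $\overline B_M\times[-1+o(1),1-o(1)]$, and every point of $\overline B_M\times\{\pm1\}$ is at distance $o(1)$ from $U^c$.

Given $|z|\le2d$, let $p=(p',t_p)$ minimize $t+|x'-z|^2/(8M^2)$ on $U^c\cap(\overline B_M\times[0,2])$. Then $p=(z,1)+o(1)$. The sublevel sets of this function are convex, so $U$ contains the open segments from $p$ to all points of $B_M\times\{0\}$. Consequently, on the line through $p$ with slope $v\in B_{M/2}$, the upper end of the chord is $p$. By \eqref{f:every}, the lower end is at height
$$g(v)=2m_v(p'-t_pv)-t_p=-1+o(1),$$
and $g$ is continuous.

Let $\mathcal Z=B_{3d}\times(-2,0)$, and let $W$ be the connected component of $U\cap\mathcal Z$ which contains $B_{3d}\times(-\frac12,0)$. Each point $x=(x',t)\in\mathcal Z$ lies on a line through $p$, with slope $v(x)\in B_{M/2}$. The continuous function $t-g(v(x))$ does not vanish on $U\cap\mathcal Z$, so it is positive on $W$. Hence, if $x\in W$, the part of the segment $[x,p]$ below $\{t=0\}$ lies in $W$.

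Apply this to the $d$ vertices $z$ of a simplex containing $\overline B_2$. Moving towards the corresponding points $p$ one after the other, we obtain the same property for every point of their convex hull. Thus, if $x=(x',t)\in W$ and $|x'|\le1$, then $x+\sigma(v,1)\in W$ for $|v|\le\frac14$ and $0\le\sigma<|t|$. This cone condition shows that, for $|y|,|v|\le\frac18$, the function $l$ is Lipschitz and equals $-1+o(1)$. The same argument, turned upside down, applies to $r$. In particular, \eqref{f:every} holds on all lines near $(0,0)$, and $a$ and $b_j$ are Lipschitz near $0$.

\smallskip
{\it (4) The ends lie on quadrics.} Let $r=r_j(y,v)$. The line $(y-rw,v+w)$ passes through the upper end of the chord on $(y,v)$, so $r_j(y-rw,v+w)\le r$, with equality for $w=0$. Hence $\nabla_vr_j=r_j\nabla_yr_j$ a.e.\ near $(0,0)$, and likewise for $l_j$. Adding the two equations, and setting $\lambda_j=\frac14(r_j-l_j)^2$, we get
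$$\nabla_y\lambda_j=2\nabla_v\big(a(v)\cdot y+b_j(v)\big)-2\big(a(v)\cdot y+b_j(v)\big)\,a(v).$$
For a.e.\ small $v$, the right-hand side is affine in $y$. Its linear part does not depend on $j$, and its constant terms have zero sum. Since $\lambda_j$ is continuous, we can let $v\to0$ and obtain \eqref{f:model}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

{\bf Outline of the proof.} By \eqref{f:crit}, \eqref{f:poho} and Proposition \ref{p:HK}, all the deficits $D_e(P)$ vanish. We shall use this only for almost every $e$. The first three steps prove the following statement, which contains (ii).

\begin{proposition}\label{p:core}
Let $U_1,U_2,U_3$ be connected regular open sets of finite measure for which {\rm(E0)} holds for a.e.\ $e$. Then the triple is separated, nested or standard.
\end{proposition}

We assume that the triple is neither separated nor nested.

\medskip
{\bf Step 1 (no exceptional lines).} The sets $U_i$ are bounded, and {\it every} linked triple of chords is nested or centred.

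\medskip
{\bf Step 2 (start).} Near some centred triple of chords which is not nested, the three boundaries lie on compatible quadrics.

\medskip
{\bf Step 3 (continuation).} These quadrics are ellipsoids, and they are the whole boundaries.

\medskip
{\bf Step 4 (conclusion).} We return to the sets $\Om_i$, take their residual parts into account, and prove (i).

\subsection{Proof of Step 1}
Given parallel chords $I_1,I_2,I_3$ on lines whose sum contains $0$, consider the trapezoidal function $\tau(x)=\mathcal H^1(I_2\cap(-x-I_3))$ on the line of $I_1$. If the chords are not linked, or nested, or centred, then
\begin{equation}\label{f:tau}
\tau\text{ takes the same value at the two ends of } I_1 .
\end{equation}
Sum over $I_2,I_3$ and integrate over their lines. By (E0) and Lemma \ref{l:const}, the function $|U_2\cap(-x-U_3)|$ is a constant $\kappa_1$ on $\partial U_1$. If $\kappa_1=0$, then $\partial U_1$ does not meet the connected set $-(U_2+U_3)$, and the triple is separated or nested. So $\kappa_1>0$. It follows that $\partial U_1$ is bounded, and hence so is $U_1$. The same holds for $U_2$ and $U_3$.

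Suppose now that some linked chords are neither nested nor centred. Write $I_i=x_i+(-b_i,f_i)e$, with $x_i\in I_i$ and $\sum x_i=0$. After reversing $e$ if necessary, the assumption is equivalent to
\begin{equation}\label{f:bad}
b_1+b_2+b_3<f_1+f_2+f_3,\qquad b_i<f_j+f_k\quad(i=1,2,3).
\end{equation}
Choose points $p_i\in U_i^c$ close to $x_i-b_ie$. Define $e'$ and $\sigma\approx1$ by $\sum p_i=-\sigma(\sum b_i)e'$, $|e'|=1$, and set $x_i'=p_i+\sigma b_ie'$. Then $\sum x_i'=0$. For the chords through the $x_i'$ in direction $e'$, we have $b_i'\le\sigma b_i$, and $f'_i$ is at least almost $f_i$. So \eqref{f:bad} still holds. By regularity, the available triples $(p_i)$ have positive measure. The map from $(p_i)$ to the direction $e'$ and the three lines is a submersion, so we contradict (E0).

\subsection{Proof of Step 2}
We first find a linked triple of chords which is not nested. Label the sets so that $U_1$ has the largest width in some fixed direction. If $\kappa_1=|U_2|$, then $p+U_2\subset-U_3$ for all $p\in\partial U_1$, and $U_3$ is wider than $U_1$. So $\kappa_1<|U_2|$, and similarly $\kappa_1<|U_3|$. Therefore $p+U_2$ and $-U_3$ cross for every $p\in\partial U_1$.

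Let $p$ be an extreme point of the convex hull of $\overline U_1$, and let $x\in U_1$ be close to $p$. Lemma \ref{l:cross} provides a segment $(a,b)$, of length at least $\rho$, and chords $I_2,I_3$ such that $x+I_2$ and $-I_3$ contain it, $a$ is an end of $x+I_2$, and $b$ is an end of $-I_3$. Let $I_1$ be the parallel chord through $x$. The three chords are linked. Since $x$ is interior to $I_1$, the inclusion $I_1+I_2\subset-I_3$ would give $b\in-I_3$. Likewise, $I_1+I_3\subset-I_2$ would give $a\in x+I_2$. Finally, $I_2+I_3\subset-I_1$ would make $x$ the midpoint of a segment of length $2\rho$ in $U_1$. This is impossible for $x$ close to the extreme point $p$.

By Step 1 these chords are centred, and so their half-lengths $\ell_i$ satisfy the strict triangle inequalities. After a rotation and translations with zero sum, $I_i=\{0\}\times(-\ell_i,\ell_i)$. Fix $\theta>0$ with $3\theta<\min_i(\ell_j+\ell_k-\ell_i)$, and let $N,\e$ be given by Proposition \ref{p:local}. Three short lines satisfying (a), with $\sum y_i=0$, carry linked chords which are not nested. Thus (c) follows from (a) and Step 1.

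The inequalities in (a) hold near $(0,0)$, by semicontinuity. To obtain (b), choose density points $p_i=(p_i',t_i)$ of $U_i^c$, very close to $(0,\ell_i)$. Apply the shear $(x',t)\mapsto(x'-tv_0,t)$, with $v_0=\sum p_i'/\sum t_i$, followed by small horizontal translations with zero sum. We may then assume that $p_i=(0,t_i)$ and $|t_i-\ell_i|<\e/2$, with (a) still true near $(0,0)$. Let $\delta\to0$ and $|v|\le N\delta$. The points $y\in B_{N\delta}$ such that the line $(y,v)$ avoids $U_i^c$ for $|t-t_i|<\delta$ have measure $o(\delta^{d-1})$, uniformly in $v$. Indeed, the corresponding segments lie in $U_i\cap B_{C\delta}(p_i)$, whose volume is $o(\delta^d)$. After dilating the variable $x'$ by $1/\delta$, both (a) and (b) hold.

So we have \eqref{f:model}. By a shear and vertical translations with zero sum, we can assume that $a=0$ and $b_i=0$. Near the ends of their chords on the axis, the sets $U_i$ are then bounded by the {\it model sets}
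$$E_i=\{(y,t):t^2<\lambda_i(y)\},\qquad\lambda_i(y)=\gamma_i+\beta_i\cdot y-Q(y),\qquad\textstyle\sum\beta_i=0 .$$
By the choice of $\theta$, the numbers $\sqrt{\gamma_i}$ satisfy the strict triangle inequalities.

\subsection{Proof of Step 3}
Let $G_i$ be the interior of the set of points $y$ such that $\lambda_i(y)>0$ and the vertical chord of $E_i$ over $y$ is a chord of $U_i$. Let $\mathcal A$ be the set of triples $(y_1,y_2,y_3)$ with zero sum such that the $\lambda_i(y_i)$ are the squared sides of a nondegenerate triangle. We know that $(0,0,0)\in\mathcal A\cap\prod G_i$.

\medskip
$\bullet$ {\it Claim 3a. If $(y_i)\in\mathcal A$, $y_1\in\overline G_1$, $y_2\in G_2$ and $y_3\in G_3$, then $y_1\in G_1$.}

$\bullet$ {\it Claim 3b. The connected component of $\mathcal A$ containing the origin lies in $\prod G_i$.}

$\bullet$ {\it Claim 3c. The triple $(E_i)$ is standard, and $U_i=E_i$.}

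\medskip
{\it Proof of Claim 3a.} Set $q_i=t^2-\lambda_i(y)$. Then $\sum\nabla q_i(x_i)=0$ whenever $\sum x_i=0$. The midpoint of a bounded chord of $E_i$ in direction $e$ is the point of its line where $\partial_eq_i=0$. Hence model chords in any nearly vertical direction are centred, if the sum of their lines contains $0$.

Call a point of $\partial E_1$ {\it good} if, in a neighbourhood of it, $E_1\subset U_1$ and $\partial E_1\subset\partial U_1$. Consider a line close to the vertical line over $y_1$. Complete it with parallel lines close to the vertical lines over $y_2$ and $y_3$. On the last two lines the model chords $I_2,I_3$ are chords of $U_2,U_3$. The three model chords are centred and not nested. So the trapezoid $\tau$ of Step 1 takes, at the ends of the model chord of $E_1$, a value strictly between $0$ and $\max\tau$, and it takes this value nowhere else. If one of these ends is good, it is the end of a chord of $U_1$. By \eqref{f:tau}, this is the model chord. The same applies to nearby lines, so the other end is good as well.

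Now pick $y^*\in G_1$ close to $y_1$; the upper end of its chord is good. For any $y$ close to $y_1$, join this point to the lower end of the model chord over $y$. The joining line is close to the vertical one over $y_1$, so that lower end is good. Hence the model chord over $y$ is a chord of $U_1$.

\medskip
{\it Proof of Claim 3b.} It is enough to show that $\mathcal A\cap\prod G_i$ is closed in $\mathcal A$. Let $(y_i)\in\mathcal A$ be a limit point, and choose $\rho$ such that $\mathcal A$ contains all zero-sum triples in $\prod B_{3\rho}(y_i)$. Take $(y_i')\in\mathcal A\cap\prod G_i$ with $|y_i'-y_i|<\rho$. Let $\sigma\in(0,\rho]$ be the largest radius such that $B_\sigma(y_i')\subset G_i$ for all $i$. If $|w|=\sigma$, Claim 3a applied to $(y_1'+w,\,y_2'-\frac w2,\,y_3'-\frac w2)$ gives $y_1'+w\in G_1$. The same holds for the other indices. So the closed balls lie in the open sets $G_i$, which forces $\sigma=\rho$. Thus $y_i\in G_i$.

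\medskip
{\it Proof of Claim 3c.} A zero-sum triple $(y_i)$ belongs to $\mathcal A$ exactly when $\lambda_i(y_i)=|\zeta_i|^2$ for some non-collinear vectors $\zeta_i$ with zero sum. Appending coordinates with zero sum to the $\zeta_i$ preserves both properties.

Suppose that $Q(v)\le0$ for some $v\ne0$. Set $w_i=\beta_i\cdot v$; if all three vanish, let instead $(w_i)$ be any nonzero triple with zero sum. For $\sigma\ge0$ we have $\lambda_i(\sigma w_iv)=\gamma_i+\mu w_i^2$, with $\mu=\mu(\sigma)\ge0$ independent of $i$. Appending the coordinates $\sqrt\mu\,w_i$, we see that the whole half-line $(\sigma w_iv)$ lies in $\mathcal A$. By Claim 3b, this contradicts the boundedness of the $U_i$.

So $Q$ is positive definite. After a linear change of $y$ and translations with zero sum, $\lambda_i(y)=R_i^2-|y|^2$. If $(y_i)\in\mathcal A$ and $0\le\sigma\le1$, appending $\sqrt{1-\sigma^2}\,y_i$ shows that $(\sigma y_i)\in\mathcal A$. Hence $\mathcal A$ is connected, and there are non-collinear planar vectors $\zeta_i$ with zero sum and $|\zeta_i|=R_i$. Given $|y_1|<R_1$, put $y_i=R_1^{-2}(\zeta_i\cdot\zeta_1)\,y_1$. The numbers $\lambda_i(y_i)$ are the squared lengths of the $\zeta_i$ after compression by the factor $(1-|y_1|^2/R_1^2)^{1/2}$ in the direction of $\zeta_1$. So $(y_i)\in\mathcal A$, and $y_1\in G_1$ by Claim 3b. Therefore $E_1\subset U_1$ and $\partial E_1\subset\partial U_1$. As $U_1$ is connected, $U_1=E_1$. The other indices are treated in the same way, and Proposition \ref{p:core} is proved.

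\subsection{Proof of Step 4}
Let $F_i$ be the residual part of $\Om_i$. We first show that, for any components $U_1,U_3$, and likewise after permuting the indices,
\begin{equation}\label{f:res}
x+U_1\text{ and }-U_3\text{ do not cross, for a.e. }x\in F_2 .
\end{equation}
Suppose that they cross at a density point $x$ of $F_2$, and take $C,a,b$ from Lemma \ref{l:cross}. For small $h$ in an open cone around $b-a$, both $a+h$ and $b-h$ lie in $C$. Choose such an $h$ for which $x+h$ is a density point of $F_2$. On the line through $a+h$ and $b$, a chord of $x+h+U_1$ starts at $a+h$ and goes beyond $b$, while a chord of $-U_3$ starts before $a+h$ and ends at $b$. These chords cross. They still cross if we move $x+h$ slightly within $F_2$, and move the two ends slightly within the complements of the two open sets. By regularity, this contradicts (E1).

\smallskip
{\it Existence of a standard triple.} Since $\int_{F_1}u_1=c_1|F_1|$, property (E3) excludes that all three sets are residual. Among all the components of the three sets, let $U$ have the largest measure; say it belongs to $\Om_1$. We have $u_1=c_1>0$ on $\partial U$. By (E2), there are $p\in\partial U$ and pieces $P_2,P_3$, not both residual, with $|P_2\cap(-p-P_3)|>0$.

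Assume that one of them is residual, say $P_2$. For a set of points $x\in P_2$ of positive measure, $x+p\in-P_3$. Then $x+U$ meets $-P_3$ and does not contain it, so $x+U\subset-P_3$ for almost all these $x$, by \eqref{f:res}. Two distinct such points give $|P_3|>|U|$, a contradiction.

Hence $P_2$ and $P_3$ are components, and $p\in-(P_2+P_3)$. The triple $(U,P_2,P_3)$ is thus not separated, and $P_2+P_3\not\subset-U$. The other two nested configurations are excluded by the maximality of $|U|$. By Proposition \ref{p:core}, the triple is standard. We denote it by $(E_1,E_2,E_3)$.

\smallskip
{\it Isolation.} We may assume that $E_i=B_{R_i}(0)$. The shell $\mathcal S=\{|R_2-R_3|<|x|<R_2+R_3\}$ is a neighbourhood of $\partial E_1$, and for $x\in\mathcal S$ the sets $x+E_2$ and $-E_3$ cross. By \eqref{f:res}, $|F_1\cap\mathcal S|=0$. If a component $U'$ of $\Om_1$ meets $\mathcal S$, then $(U',E_2,E_3)$ is either standard or satisfies $E_2+E_3\subset-U'$. In both cases $0\in U'$, so $U'=E_1$. The same argument applies to $E_2$ and $E_3$, and (i) follows. \qed

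\medskip
In the setting of Remark \ref{r:ball}, centre the ball $\Om_3$ at the origin. Then \eqref{f:poho2} still gives \eqref{f:poho}. The average over $e$ of $\frac12\int_{\Om_3}(u_3(x^+)+u_3(x^-))\,dx$ is $c_3|\Om_3|$. So the deficits vanish for a.e.\ $e$, and the proof is unchanged.

\section{Proofs of Corollary \ref{c:young} and Theorem \ref{t:bll}}

\subsection{Proof of Corollary \ref{c:young}}
Define $f_i$ at every point by means of its equation, so that it is lower semicontinuous. The open sets $S_i=\{f_i>0\}$ satisfy $S_i=-(S_j+S_k)$. Hence $S_1=S_1+S_3-S_3$, and so $S_1=\R^d$; likewise for $S_2,S_3$. With $p_i'=p_i/(p_i-1)$, the functions $g_i(x,s)=f_i(x)e^{-p_i's^2}$ solve the same system in $\R^{d+1}$, with new constants $\lambda_i$. Set $T=\iint g_1(x)g_2(y)g_3(-x-y)=\lambda_i\int g_i^{p_i}$.

For $t=(t_1,t_2,t_3)$, consider the open sets $\{g_i>t_i\}$, which have no residual part. At the ends of their chords, $g_j*g_k(-\,\cdot)\le\lambda_it_i^{p_i-1}$. Integrating in $t$ the identity which proves \eqref{f:HK}, we get
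$$2T+\int\sum_PD_e(P)\,dt\le\sum_i\int_0^\infty\lambda_it_i^{p_i-1}|\{g_i>t_i\}|\,dt_i=\sum_i\frac T{p_i}=2T .$$
So, for a.e.\ $t$, Proposition \ref{p:core} applies to all triples of components.

Take generic points $x_i$ with zero sum. Choose a generic $t$ for which the vertical chords of $\{g_i>t_i\}$ over $x_i$ are long and have nearly the same length. They are centred and not nested, so the components $U_i$ containing them are ellipsoids. Over its projection to $\R^d$, the set $U_i$ is given a.e.\ by $p_i's^2<\log f_i(x)-\log t_i$. Hence $\log f_i$ is a strictly concave quadratic polynomial on this projection. As $t\to0$, the projection contains any given ball. \qed

\subsection{Proof of Theorem \ref{t:bll}}
The condition is sufficient by a change of variables. Fix the measures $V_j=|\Om_j|$. Let $R_j$ be the radius of $\Om_j^*$, let $u_j^*$ be the functions associated with the balls, and let $c_j$ be the value of $u_j^*$ on $\partial\Om_j^*$. Admissibility means that $c_j>0$. Denote by $\mathcal M$ the set of maximizing tuples, and by $\mathcal E\subset\mathcal M$ the set of those described in the statement.

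\medskip
$\bullet$ {\it Claim A. We have $u_j^*>c_j$ in $\Om_j^*$, and $u_j^*<c_j$ outside its closure.}

$\bullet$ {\it Claim B. For a tuple in $\mathcal M$, $\Om_j=\{u_j>c_j\}$, the residual parts are null, and all the deficits vanish.}

$\bullet$ {\it Claim C. A tuple in $\mathcal M$ which is close enough in $L^1$ to the balls belongs to $\mathcal E$.}

\medskip
These claims imply the theorem. Indeed, $\mathcal E$ is closed in $L^1$. By Claim C and invariance, it is open in $\mathcal M$. Continuous Steiner symmetrization \cite{BLL,Br} joins any tuple to its Steiner symmetral by an $L^1$-continuous path, along which the measures are constant and $J$ does not decrease. For a suitable sequence of directions, the iterated symmetrals of all the sets converge to the balls \cite{Vo}. Hence $\mathcal M$ is connected, and $\mathcal M=\mathcal E$.

\medskip
{\it Proof of Claim A.} Let $j=1$. The function $u_1^*$ is radial and log-concave, so it is enough to exclude that it is constant on $\Om_1^*$. In that case, the fibres $T_x=T\cap\{L_1X=x\}$ of the convex set $T=\{X:L_iX\in\Om_i^*\ \forall i\}$ all have the same volume. By the equality case of the Brunn--Minkowski inequality, $T_x=T_0+\Lambda x$, with $\Lambda$ linear. Rotation invariance gives $\Lambda x=(w_1x,\dots,w_nx)$, with $w\in\R^n$ and $L_1w=1$. For $i\ne1$, since $c_i>0$, there is a point $X\in\partial T$ at which only the $i$-th constraint is an equality. Then $X+\Lambda x\in\overline T$ for all small $x$, which forces $L_iw=0$. So $L_1$ is not in the span of the other forms, against irreducibility.

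\medskip
{\it Proof of Claim B.} The maximal value $J^*(V_1,\dots,V_m)$ is of class $C^1$ and homogeneous of degree $n$, with $\partial_jJ^*=c_j$. Hence $nJ^*=\sum c_jV_j$. By Claim A, for every set $E$ of finite measure,
$$\int_Eu_j\le J^*(\dots,|E|,\dots)\le J^*+c_j(|E|-V_j),$$
and the last inequality is strict unless $|E|=V_j$. So $\Om_j$ maximizes $\int_E(u_j-c_j)$, and all maximizers of this integral have the same measure. It follows that $\Om_j=\{u_j>c_j\}$ and $|\{u_j=c_j\}|=0$. By continuity $u_j=c_j$ on $\partial\Om_j$, and we conclude by Proposition \ref{p:HK}.

\medskip
{\it Proof of Claim C.} By \eqref{f:cont} and Claims A and B, we may assume that $(1-\delta)\Om_j^*\subset\Om_j\subset(1+\delta)\Om_j^*$, with $\delta$ as small as we wish. Let $U_j$ be the component of $\Om_j$ containing the origin. The choices below concern only the balls, so they serve, after rotation, for every direction $e$. We take $e$ vertical.

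For $y\in(\R^{d-1})^n$ with $L_1y=0$ and $|L_jy|<R_j$ for all $j$, apply the notation of Lemma \ref{l:poly} to the vertical chords of the balls over the points $L_jy$. The function $\tau_1$ is even and log-concave, and $u_1^*(se)$ is proportional to the integral in $y$ of $\tau_1(s)$. The ratio $\tau_1(R_1)/\tau_1(0)$ is continuous in $y$. By Claim A and $c_1>0$, it is neither identically $1$ nor identically $0$. We fix $y$ such that
\begin{equation}\label{f:slope}
0<\tau_1(R_1)<\tau_1(0).
\end{equation}
The index $1$ is then active. Moreover $L_1$ lies in the span of the other active forms: otherwise $K$ would be a prism, and $\tau_1$ would be constant on $(-R_1,R_1)$. So there is a minimal linear relation $\sum_{j\in S}\alpha_jL_j=0$ among active forms, with $1\in S$, $\alpha_j\neq0$ and $\#S\ge3$.

For nearby lines, and $\delta$ small, the chords of the $U_j$ are close to those of the balls. So the indices in $S$ remain active. Also, $\tau_1$ remains positive and smaller than $\tau_1(0)$ near $R_1$, and hence is strictly decreasing there, by log-concavity.

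{\it There are no other components.} Another component of $\Om_1$ would lie close to $\partial\Om_1^*$. Choose $e$ pointing towards it. Then, for an open set of lines, it has a chord at whose ends $\tau_1$ takes two distinct positive values. The corresponding polytope is not symmetric, against Claim B and Lemma \ref{l:poly}. Thus $\Om_1=U_1$, and likewise for every index. If $d=1$, all the indices are active for the intervals $U_j$, and Lemma \ref{l:poly} ends the proof. From now on $d\ge2$.

{\it Each $U_j$ is an ellipsoid.} By Claim B and Lemma \ref{l:poly}, the midpoints satisfy $\sum_{j\in S}\alpha_jm_j=0$ for almost all nearby tuples of lines. By minimality, the map $y'\mapsto(\alpha_jL_jy')_{j\in S}$ is onto the zero-sum tuples. Translate the sets $\alpha_jU_j$ by $-(\alpha_jL_jy,0)$, and dilate the horizontal variable so much that the balls satisfy (a) and (b) of Proposition \ref{p:local} with room to spare. For $\delta$ small, the sets $\alpha_jU_j$, $j\in S$, then satisfy all its hypotheses.

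Consequently, near each direction $e$, the radial function $\varrho(e)=\sup\{\sigma:[0,\sigma e]\subset U_1\}$ is analytic, and the points $\varrho(e')e'$ lie on a quadric $\{q=0\}$ with $q(0)<0$. By analytic continuation on the sphere, a single polynomial $q$ serves for all directions. It vanishes on both sides of the origin on every line through it. So $\{q<0\}$ is an ellipsoid contained in $U_1$, whose boundary lies in $\partial U_1$. Hence it equals $U_1$. The same holds for every index.

{\it The ellipsoids are compatible.} Fix $e$. The midpoints of the chords of $U_j$ are now given by an affine function $m_j$ on $e^\perp$. By continuity, equality holds in Lemma \ref{l:poly} for every $y$ in the convex open set where the polytope $K(y)$ is nonempty. Its centre $c(y)$ satisfies $L_jc(y)=m_j(L_jy)$ for all active $j$. The active forms span the dual space and remain active nearby, so $c$ is affine. Since $u_j>0$ on $\partial U_j$, each index is active on some open set. Therefore $L_jc(y)=m_j(L_jy)$ for all $j$ and $y$.

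For any minimal relation $\sum\alpha_jL_j=0$, we deduce that $\sum\alpha_jm_j(y_j)=0$ whenever $\sum\alpha_jy_j=0$. So the hyperplanes of midpoints of the ellipsoids involved are parallel, and their centres $z_j$ are such that $\sum\alpha_jz_j$ lies in the parallel hyperplane through the origin. As $e$ is arbitrary, these ellipsoids are homothetic and $\sum\alpha_jz_j=0$. The minimal relations generate all relations, so $z_j=L_jZ$ for some $Z$. By irreducibility, any two indices are joined by a chain of minimal relations, so all the ellipsoids are homothetic. \qed

\begin{remark}
Two questions are left open. We do not know whether \eqref{f:crit} implies \eqref{f:poho} when none of the three sets has finite perimeter. And for the general functional \eqref{f:J} we have classified the maximizers, but not all the critical points.
\end{remark}

\end{document}
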